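\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Nab}{N_{\mathrm{ab}}}
\newcommand{\Ncur}{N_{\mathrm{cur}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
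\DeclareMathOperator{\ST}{ST}

\begin{document}

\title[A local limit theorem in genus three]{A local limit theorem for the number of points on curves of genus three over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to an error tending to zero in total variation, the distribution of the number of points on a random curve of genus $3$ over $\F_q$. It is the Sato--Tate density multiplied by a product of $\ell$-adic densities. Over prime fields this is the genus $3$ case of a conjecture of Ballini, Lombardo and Verzobio. The result holds in every characteristic and extends to the whole zeta function. As an application, the order of the Jacobian has an even number of prime factors with probability tending to $1/2$.
\end{abstract}

\maketitle

\section{Introduction and Statement of Main Results}\label{intro}

Let $q$ be a power of a prime $p$. If $A$ is an abelian threefold over $\F_q$, the characteristic polynomial of its Frobenius endomorphism has the form $X^3h_A(X+q/X)$, where
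$$h_A(Y)=Y^3-b_1Y^2+b_2Y-b_3\in\Z[Y]$$
has all its roots in $[-2\sqrt q,2\sqrt q]$. We identify monic cubics with their coefficient vectors $(b_1,b_2,b_3)$. For a smooth projective geometrically connected curve $C$ of genus $3$, put $h_C=h_{\Jac C}$. This cubic determines the zeta function of $C$, and
$$\#C(\F_q)=q+1-b_1,\qquad \#\Jac C(\F_q)=h_C(q+1).$$
We are concerned with the weighted counts
$$\Nab(h)=\sum_{h_A=h}\frac{1}{\#\Aut A},\qquad \Ncur(h)=\sum_{h_C=h}\frac1{\#\Aut C},$$
taken over the $\F_q$-isomorphism classes of principally polarized abelian threefolds and of genus $3$ curves. A \emph{random curve} is one chosen with probability proportional to $1/\#\Aut C$, and $P_q(t)$ denotes the probability that it has exactly $q+1-t$ rational points.

The expected answers are built from random matrices, one for each place of $\Q$. If $h$ has roots $y_1,y_2,y_3$, set
$$\Delta=\Delta(h)=\prod_{i<j}(y_i-y_j)^2\prod_i(4q-y_i^2).$$
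Let $\Omega_q\subset\R^3$ be the set of monic cubics with all roots in $[-2\sqrt q,2\sqrt q]$.

\begin{defn}\label{densities}
(a) Put $\nu_\infty(h)=(2\pi)^{-3}q^{-6}\sqrt{\Delta(h)}$ on $\Omega_q$, and $\nu_\infty=0$ elsewhere. By the Weyl integration formula, this is the density of $\prod_j(Y-2\sqrt q\cos\theta_j)$, where $e^{\pm i\theta_j}$ are the eigenvalues of a random element of $\mathrm{USp}(6)$. Let $\ST(x)$ be the density of the trace on $\mathrm{USp}(6)$.

(b) For a prime $\ell\neq p$, let $G_\ell$ be the set of $\gamma\in\GSp_6(\Z_\ell)$ with multiplier $q$, and define $h_\gamma$ by $\det(X-\gamma)=X^3h_\gamma(X+q/X)$. Let $G_p=\GL_3(\Z_p)$, with $h_\gamma(Y)=\det(Y-\gamma)$. Give each $G_\ell$ its invariant probability measure. For $M\geq1$, put
\begin{align*}
\nu^{(M)}(h)&=\prod_{\ell^k\| M}\ell^{3k}\Prob_{G_\ell}\bigl(h_\gamma\equiv h \bmod \ell^k\bigr),\\
\tau^{(M)}(t)&=\prod_{\ell^k\| M}\ell^{k}\Prob_{G_\ell}\bigl(\tr\gamma\equiv t \bmod \ell^k\bigr).
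\end{align*}
Finally, let $\tau_\ell(t)=\lim_{k\to\infty}\tau^{(\ell^k)}(t)$.
\end{defn}

The limit exists and $\tau_\ell(t)=1+O(\ell^{-2})$; see Lemma \ref{fourier}. Our first result says that $\Nab(h)$ is governed, on average, by the real place and finitely many primes.

\begin{theorem}\label{thm ab}
Let $\eta>0$ and $M_0\geq1$. There is a multiple $M$ of $M_0$ such that, for all sufficiently large prime powers $q$,
$$\sum_{h\in\Z^3}\left|q^{-6}\Nab(h)-\nu_\infty(h)\nu^{(M)}(h)\right|<\eta.$$
\end{theorem}

A general principally polarized threefold over $\F_q$ is either a Jacobian or the quadratic twist of one, and twisting changes the sign of $b_1$. Counting abelian varieties therefore gives access only to $P_q(t)+P_q(-t)$. The second result removes this ambiguity.

\begin{theorem}\label{thm cur}
As $q\to\infty$ through all prime powers,
$$\sum_{h\in\Z^3}\left|\Ncur(h)-\Nab(h)\right|=o(q^6).$$
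In particular, Theorem \ref{thm ab} holds with $\Ncur$ in place of $\Nab$.
\end{theorem}

Summing over $b_2$ and $b_3$ gives the local limit theorem of the title.

\begin{theorem}\label{thm trace}
As $q\to\infty$ through all prime powers,
$$\sum_{t\in\Z}\left|P_q(t)-\frac1{\sqrt q}\ST\!\left(\frac t{\sqrt q}\right)\prod_\ell\tau_\ell(t)\right|\longrightarrow0.$$
\end{theorem}

A formula of this shape was conjectured for every genus by Ballini, Lombardo and Verzobio \cite{BLV}. When $q$ is prime the factor at $p$ may be omitted, and Theorem \ref{thm trace} is the genus $3$ case of their conjecture. For other $q$, the factor at $p$ is the one specified in Definition \ref{densities}. We do not prove an asymptotic formula for each individual $t$, and the method does not reach genus $4$.

Section \ref{history1} reviews earlier work on these distributions, and Section \ref{prelim} collects the local facts we need. Theorem \ref{thm ab} is proved in Section \ref{proof ab}. Section \ref{history2} recalls what is known about Jacobians among abelian threefolds, and Section \ref{proof cur} contains the proof of Theorem \ref{thm cur}. We deduce Theorem \ref{thm trace} in Section \ref{proof trace} and give two corollaries in Section \ref{cors}.

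\section{Recent History: Frobenius Distributions and Local Densities}\label{history1}

Katz and Sarnak \cite{KS} proved that the normalized trace of a random curve of fixed genus follows the Sato--Tate law. The monodromy of the universal curve likewise gives the distribution of the zeta function modulo a fixed integer prime to $p$; see \cite{Cha,BLV}. These theorems describe $t$ in long intervals and in residue classes. They say nothing about how the probability is shared among the individual integers in such a set.

Bergstr\"om, Howe, Lorenzo Garc\'ia and Ritzenthaler \cite{BHLR} found lower order terms for the moments. They also proposed a conjecture for individual traces and studied the asymmetry between $t$ and $-t$ in genus $3$. The conjecture of \cite{BLV} modifies theirs by inserting $\ell$-adic factors.

In genus $1$, such factors appear in Gekeler's product formula for the size of an isogeny class \cite{Ge}. David, Koukoulopoulos and Smith \cite{DKS} and Ma \cite{Ma} derived statistical results from it by truncating the product. Achter, Altu\u g, Garcia and Gordon \cite{AAGG} extended Gekeler's formula to principally polarized abelian varieties. To our knowledge, Z.~Y.~Ma and J.~W.~Yap have used that extension to treat the trace of a random principally polarized abelian variety over a prime field, which covers curves of genus $2$. Theorem \ref{thm ab} belongs to this circle of ideas, and Proposition \ref{mass} below is a form of the formula of \cite{AAGG}. The step that has been missing in genus $3$ is Theorem \ref{thm cur}.

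To truncate the product we use the following zero density estimate.

\begin{theorem}[Kowalski and Michel \cite{KM}, Thm. 2]\label{km}
For each $q$, let $S_q$ be a set of cuspidal automorphic representations of $\GL_3$ over $\Q$. Suppose that they satisfy the Ramanujan conjecture and have the same gamma factor, and that their conductors and $\#S_q$ are bounded by a fixed power of $q$. There are constants $B,c$ such that, for $3/4\leq\alpha<1$ and $T\geq2$, the total number of zeros of their $L$-functions in $\Re s\geq\alpha$, $|\Im s|\leq T$ is $O(T^Bq^{c(1-\alpha)})$.
\end{theorem}

\section{Preliminaries on Local Densities}\label{prelim}

The map $\gamma\mapsto h_\gamma$ from $G_\ell$ to $\Z_\ell^3$ is a submersion where $\Delta\neq0$. The image of the invariant measure therefore has a locally constant density $\nu_\ell(h)$ on that set. The first lemma expresses it as an orbital sum, as in \cite{AAGG}.

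If $\mathbf T$ is a torus over a local field, we measure its points with the absolute value of the form $\omega_{\mathbf T}=\bigwedge_i d\xi_i/\xi_i$, where the $\xi_i$ are a basis of the geometric character group. Write $\Gamma_\ell=\Sp_6(\Z_\ell)$ for $\ell\neq p$, and $\Gamma_p=\GL_3(\Z_p)$.

\begin{lemma}\label{weyl}
If $\Delta(h)\neq0$, then
$$\nu_\ell(h)=|\Delta(h)|_\ell^{1/2}\sum_\gamma\frac1{\vol Z(\gamma)}.$$
Here $\gamma$ runs over the $\Gamma_\ell$-conjugacy classes in $G_\ell$ with $h_\gamma=h$, and $Z(\gamma)$ is the centralizer in $\Gamma_\ell$.
\end{lemma}

\begin{proof}
Suppose $\ell\neq p$. Let $\mathbf T$ be the centralizer of $\gamma$ in $\Sp_6$, and let $W$ be a small neighbourhood of $1$ in $\mathbf T(\Q_\ell)$. Write the eigenvalues of $\gamma$ as $\pi_i$ and $\bar\pi_i=q/\pi_i$, so that $y_i=\pi_i+\bar\pi_i$.

The Weyl discriminant $\prod_\alpha(1-\alpha(\gamma))$ equals $\Delta$ up to a unit. Hence the set of $\Gamma_\ell$-conjugates of elements of $W\gamma$ has measure $|\Delta|_\ell\vol W/\vol Z(\gamma)$. On the other hand,
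$$db_1\,db_2\,db_3=\pm\prod_{i<j}(y_i-y_j)\,dy_1\,dy_2\,dy_3,\qquad dy_i=(\pi_i-\bar\pi_i)\frac{d\pi_i}{\pi_i},$$
so the image of this set in $\Z_\ell^3$ has measure $|\Delta|_\ell^{1/2}\vol W$. Dividing and summing over $\gamma$ gives the formula.

For $\ell=p$, both sides vanish if $p\mid b_3$. Otherwise the $y_i$ and the $4q-y_i^2$ are units, and the same computation applies to $\GL_3$.
\end{proof}

\begin{lemma}\label{lower}
There is an absolute constant $C$ such that $\nu_\ell(h)\geq1-C\ell^{-1/2}$ whenever $\Delta(h)\neq0$, provided that $p\nmid b_3$ if $\ell=p$.
\end{lemma}

\begin{proof}
Suppose $\ell\neq p$. Over $\overline\F_\ell$, scaling by $\sqrt q$ identifies $\gamma\mapsto h_\gamma$ with the Steinberg map of $\Sp_6$. By \cite{St}, this map is smooth at the regular elements, and the regular elements of each fibre form a single conjugacy class, of dimension $18$. By Lang--Weil, there are $\ell^{18}(1+O(\ell^{-1/2}))$ regular elements over $\F_\ell$ above $h\bmod\ell$. The residue class of each has measure at least $\ell^{-21}$ in $G_\ell$. By smoothness, this measure is spread uniformly over the class of $h$ modulo $\ell$, which has measure $\ell^{-3}$. The argument for $\GL_3$ is identical, with dimensions $6$ and $9$.
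\end{proof}

\begin{lemma}\label{fourier}
The limits $\tau_\ell(t)$ exist and equal $1+O(\ell^{-2})$. For all $q$, $t$ and $M$,
$$\Bigl|\prod_\ell\tau_\ell(t)-\tau^{(M)}(t)\Bigr|\leq\sum_{m\nmid M}\frac{2^{\omega(m)}}{m^2},$$
where $\omega(m)$ is the number of distinct primes dividing $m$.
\end{lemma}

\begin{proof}
By Fourier expansion, it is enough to show that for $\ell\nmid a$ the mean of $\exp(2\pi i\,a\tr\gamma/\ell^k)$ over $G_\ell$ has absolute value at most $2\ell^{-3k}$.

Let $\ell\neq p$, and let $(c_{ij})$ be the lower left $3\times3$ block of $\gamma$. Multiplying $\gamma$ on the right by $\left(\begin{smallmatrix}1&S\\0&1\end{smallmatrix}\right)$, with $S$ symmetric, adds $\sum c_{ij}S_{ij}$ to the trace. Averaging over $S$, we see that the mean is bounded by the probability that $c_{ii}\equiv0$ and $c_{ij}\equiv-c_{ji}\pmod{\ell^k}$ for all $i,j$.

Choose the first three columns of $\gamma$ in turn. The $j$th is uniformly distributed on a subset of relative measure $1-\ell^{2j-8}$ of the orthogonal complement of the earlier ones. This complement is a direct summand of rank $7-j$. Our conditions prescribe the $j$ coordinates $c_{1j},\dots,c_{jj}$ modulo $\ell^k$, and at least one of these coordinates is nonzero modulo $\ell$ on the complement. The probability is thus at most $\prod_{j=1}^3\ell^{-k}(1-\ell^{2j-8})^{-1}<2\ell^{-3k}$.

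For $\ell=p$, average over right multiplication by upper unitriangular matrices. The mean is then bounded by the probability that $\gamma$ is upper triangular modulo $p^k$, which is at most $p^{-3k}$.
\end{proof}

\section{Proof of Theorem \ref{thm ab}}\label{proof ab}

We obtain a lower bound for $\Nab(h)$ at most $h$, and then observe that these lower bounds account for nearly all threefolds.

Let $h\in\Omega_q\cap\Z^3$ be irreducible. Let $y$ be a root of $h$, and let $\pi$ be a root of $X^2-yX+q$. Then $K=\Q(\pi)$ is a sextic CM field with real subfield $K^+=\Q(y)$. Write $\chi$ for the quadratic character of $K/K^+$, and $L_\ell(s,\chi)$ for the product of the Euler factors of $L(s,\chi)$ above $\ell$.

\begin{prop}\label{mass}
If $h\in\Omega_q\cap\Z^3$ is irreducible and $p\nmid b_3$, then
$$\Nab(h)=q^6\nu_\infty(h)L(1,\chi)\prod_{\ell}\frac{\nu_\ell(h)}{L_\ell(1,\chi)}.$$
The factors with $\ell\nmid p\Delta$ are equal to $1$.
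\end{prop}

\begin{proof}
The isogeny class is ordinary. By the theorems of Deligne \cite{De} and Howe \cite[\S4]{Ho}, its principally polarized members correspond to pairs $(\Lambda,\delta)$ of the following kind. The element $\delta\in K^\times$ satisfies $\bar\delta=-\delta$ and has prescribed signs at the three infinite places. The lattice $\Lambda\subset K$ is stable under $R=\Z[\pi,\bar\pi]$ and self-dual for the form $\operatorname{Tr}_{K/\Q}(\delta u\bar v)$. Isomorphisms are given by the action $x(\Lambda,\delta)=(x\Lambda,\delta/x\bar x)$ of $K^\times$.

Let $\mathbf T$ be the $\Q$-torus defined by $x\bar x=1$. Let $\mathcal X_\ell$ be the set of classes of such pairs over $\Z_\ell$. We claim that
\begin{equation}\label{localsum}
\sum_{x\in\mathcal X_\ell}\frac1{\vol\Aut x}=|\Delta|_\ell^{-1/2}\nu_\ell(h).
\end{equation}
For $\ell\neq p$, the set $\mathcal X_\ell$ is the set of conjugacy classes in Lemma \ref{weyl}. For $\ell=p$, the element $y$ is a unit, so Hensel's lemma gives $R\otimes\Z_p=\Z_p[y]\times\Z_p[y]$, with the factors exchanged by conjugation. A self-dual lattice is then the sum of a $\Z_p[y]$-lattice and its dual. So $\mathcal X_p$ is the set of conjugacy classes in $\GL_3(\Z_p)$ with characteristic polynomial $h$, and \eqref{localsum} again follows from Lemma \ref{weyl}.

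If $\ell\nmid p\Delta$, then $R\otimes\Z_\ell$ is maximal and unramified. In that case $\mathcal X_\ell$ has one element, whose automorphism group has volume $L_\ell(1,\chi)^{-1}$. This proves the last assertion.

Fix a collection $(x_\ell)\in\prod_\ell\mathcal X_\ell$. Together with the prescribed signs, it specifies $\delta/(\pi-\bar\pi)$ modulo norms at every place of $K^+$. By class field theory, it comes from a global pair exactly when the product of the corresponding norm residue symbols is $1$, and then $\delta$ is unique up to global norms. In that case the global classes above $(x_\ell)$ are indexed by $\mathbf T(\Q)\backslash\mathbf T(\mathbb A_f)/\prod_\ell\Aut x_\ell$.

The Tamagawa number of $\mathbf T$ is $2$ \cite{On}. It can be computed with $\omega_{\mathbf T}$, because this form is a rational form multiplied by the square root of a rational number. Since $\vol\mathbf T(\R)=(2\pi)^3$, the weighted number of classes above $(x_\ell)$ is
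\begin{equation}\label{genus}
\frac{2L(1,\chi)}{(2\pi)^3}\prod_\ell\frac1{L_\ell(1,\chi)\vol\Aut x_\ell}.
\end{equation}

Replacing $\delta$ by $-\delta$ at every finite prime is an involution of $\prod_\ell\mathcal X_\ell$ which preserves \eqref{genus}. It multiplies the product of the symbols by $(-1)^3$, since $K^+$ has three real places. Hence $\Nab(h)$ is half the sum of \eqref{genus} over all collections. Now apply \eqref{localsum} and the product formula $\prod_\ell|\Delta|_\ell^{-1/2}=\sqrt\Delta$.
\end{proof}

Next we shorten the Euler product. Write $a_h(\ell)$ for the coefficient of $\ell^{-s}$ in $L(s,\chi)$, so that $|a_h(\ell)|\leq3$. For odd $\ell\nmid p\Delta$, it equals
$$X_\ell(h)=\sum_{u\in\F_\ell,\ h(u)=0}\left(\frac{u^2-4q}{\ell}\right).$$
The set $\Omega_q\cap\Z^3$ lies in the box
$$B_q=\{h\in\Z^3:\ |b_1|\leq6q^{1/2},\ |b_2|\leq12q,\ |b_3|\leq8q^{3/2}\},$$
whose cardinality has order $q^3$.

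\begin{lemma}\label{short}
There is a constant $\kappa\geq2$ with the following property. Put $v=(\log q)^\kappa$ and fix $z\geq2$. Then all but $o(q^3)$ of the $h\in\Omega_q\cap\Z^3$ are irreducible and satisfy
$$\log\frac{L(1,\chi)}{\prod_{\ell\leq z}L_\ell(1,\chi)}=\sum_{z<\ell\leq v^2}\frac{a_h(\ell)}\ell e^{-\ell/v}+O(1/z)+o(1).$$
\end{lemma}

\begin{proof}
For irreducible $h$, let $\rho_h$ be the three-dimensional Artin representation induced from $\chi$. If $\rho_h$ is reducible, it has a one-dimensional constituent, whose restriction to $K^+$ is $\chi$. Then, at every prime $\ell\nmid2p\Delta$ for which $h$ splits completely, the three symbols in $X_\ell(h)$ agree.

For odd $\ell\neq p$ we have
\begin{equation}\label{charsum}
\sum_{u\in\F_\ell}\left(\frac{u^2-4q}\ell\right)=-1.
\end{equation}
So for all large $\ell\neq p$, a proportion bounded away from $0$ of the monic cubics modulo $\ell$ have three distinct roots, with nonzero symbols that do not all agree. Similarly, a proportion bounded away from $0$ are irreducible. Sieving $B_q$ by arbitrarily many such primes shows that $h$ and $\rho_h$ are irreducible, with $o(q^3)$ exceptions.

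For the remaining $h$, the function $L(s,\chi)$ is the $L$-function of a cuspidal representation of $\GL_3$ over $\Q$ \cite[\S14]{JPSS}. It satisfies the Ramanujan conjecture, its conductor is $q^{O(1)}$, and its gamma factor is independent of $h$, since $\chi$ is totally odd. A given $L$-function determines the Galois closure of $K$, hence determines $K$ up to $O(1)$ possibilities. A Weil $q$-number in $K$ generates an ideal dividing $(q)$, and that ideal determines it up to a root of unity. So each $L$-function arises from $O((\log q)^6)$ cubics.

Apply Theorem \ref{km} with $T=\log q$ and with $\alpha$ so close to $1$ that $c(1-\alpha)\leq1$. After discarding a further $o(q^3)$ cubics, $L(s,\chi)$ has no zero in $\Re s\geq\alpha$, $|\Im s|\leq T$. Put $\beta=(1-\alpha)/2$ and $\kappa=2/\beta$. The convexity bound and the Borel--Carath\'eodory theorem give $\log L(s,\chi)\ll\log q$ for $\Re s\geq1-\beta$, $|\Im s|\leq T-2$.

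Write $\log L(s,\chi)=\sum_nc_nn^{-s}$. Then
$$\sum_n\frac{c_n}ne^{-n/v}=\frac1{2\pi i}\int_{(1)}\log L(1+s,\chi)\Gamma(s)v^s\,ds.$$
Move the part of the contour with $|\Im s|\leq T-2$ to $\Re s=-\beta$. The right side becomes
$$\log L(1,\chi)+O\bigl((v^{-\beta}+ve^{-T})\log q\bigr)=\log L(1,\chi)+o(1).$$
On the left, the powers of primes $\ell\leq z$ contribute $\sum_{\ell\leq z}\log L_\ell(1,\chi)+o(1)$. The higher powers of primes $\ell>z$ contribute $O(1/z)$, and the primes $\ell>v^2$ contribute $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm ab}]
Fix a large $z$ exceeding every prime factor of $M_0$. Implied constants below are absolute, while the $o(1)$ terms may depend on $z$ and $M$.

\emph{Choice of $M$.} For a fixed $\ell\neq p$, regard $q$ as a point of the compact set $\Z_\ell^\times$. The probability that $\ell^r\mid\Delta(h_\gamma)$ is continuous in $q$ and decreases to $0$ as $r\to\infty$, so it does so uniformly in $q$. It also tends to $0$ uniformly when $\ell=p$, as it then depends only on the discriminant of $h_\gamma$. Choose $r$ so that these probabilities, summed over $\ell\leq z$, are at most $1/z$.

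The density $\nu_\ell(h)$ is locally constant in $(q,h)$ on the compact set where $\ell^r\nmid\Delta$; for $\ell=p$ it does not depend on $q$. Hence there is $k\geq r$, independent of $q$, such that $M=\prod_{\ell\leq z}\ell^k$ is a multiple of $M_0$ and
\begin{equation}\label{smallprimes}
\prod_{\ell\leq z}\nu_\ell(h)=\nu^{(M)}(h)\quad\text{whenever }\ell^r\nmid\Delta(h)\text{ for all }\ell\leq z.
\end{equation}

Give each $h\in\Z^3$ the weight $w(h)=\nu_\infty(h)\nu^{(M)}(h)$. We can write
\begin{equation}\label{sigma}
\nu_\infty(h)=q^{-3}\sigma(b_1q^{-1/2},b_2q^{-1},b_3q^{-3/2}),
\end{equation}
where $\sigma$ is a fixed continuous probability density with compact support. Riemann sums in each class modulo $M$ give $\sum_hw(h)=1+o(1)$. They also show that the $h$ excluded in \eqref{smallprimes} have total weight at most $1/z+o(1)$. The exceptions in Lemma \ref{short} have weight $o(1)$. The $h$ with $p\mid b_3$ have weight $0$ if $p\leq z$, and weight $O(1/z)+o(1)$ otherwise.

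\emph{The large primes.} Put
$$S_1(h)=\sum_{\substack{z<\ell\leq v^2\\ \ell\neq p}}\frac{X_\ell(h)}\ell e^{-\ell/v},\qquad
S_2(h)=\sum_{\substack{z<\ell\leq v^2\\ \ell\mid\Delta(h)}}\ell^{-1/2}.$$
We have $w(h)\ll q^{-3}\nu^{(M)}(h)$, and $\nu^{(M)}$ has mean $1$. Within each class modulo $M$, the box $B_q$ is equidistributed modulo any product of at most two distinct primes in $(z,v^2]$, with relative error $O(Mv^4q^{-1/2})$.

By \eqref{charsum}, the mean of $X_\ell$ modulo $\ell$ is $-1/\ell$. Also $\Delta$ is a polynomial of degree $4$ in $b_3$ with leading coefficient $\pm27$, so $\ell\mid\Delta$ for a proportion at most $4/\ell$ of the classes modulo $\ell$. Therefore
$$\sum_hw(h)S_1(h)^2\ll z^{-1}+o(1),\qquad\sum_hw(h)S_2(h)\ll z^{-1/2}+o(1).$$
It follows that $|S_1|\leq z^{-1/4}$ and $S_2\leq z^{-1/4}$ outside a set of weight $O(z^{-1/4})+o(1)$.

Suppose that $h\in\Omega_q\cap\Z^3$ avoids all the exceptional sets. Since $0<\Delta\ll q^6$, the primes $\ell>v^2$ dividing $\Delta$ satisfy $\sum\ell^{-1/2}\ll(\log q)/v=o(1)$. Lemma \ref{lower} now gives
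$$\prod_{\ell>z}\frac{\nu_\ell(h)}{L_\ell(1,\chi)}\geq1-O(z^{-1/4})-o(1).$$
The sum in Lemma \ref{short} is $S_1+O(S_2+1/z)=O(z^{-1/4})$. Combining these facts with Proposition \ref{mass} and \eqref{smallprimes}, we find
$$q^{-6}\Nab(h)\geq\bigl(1-O(z^{-1/4})-o(1)\bigr)w(h).$$
Taking the exceptional sets into account,
\begin{equation}\label{onesided}
\sum_h\max\{w(h)-q^{-6}\Nab(h),0\}\ll z^{-1/4}+o(1).
\end{equation}

\emph{Total mass.} The moduli space of principally polarized threefolds is geometrically irreducible of dimension $6$ in every characteristic \cite{FC}. By Lang--Weil, $\sum_hq^{-6}\Nab(h)=1+o(1)=\sum_hw(h)+o(1)$. So $\sum_h|q^{-6}\Nab(h)-w(h)|$ is twice the sum in \eqref{onesided}, up to $o(1)$. Taking $z$ large in terms of $\eta$ finishes the proof.
\end{proof}

\section{Recent History: Jacobians Among Abelian Threefolds}\label{history2}

Let $\cM$ and $\cA$ be the moduli stacks of genus $3$ curves and of principally polarized abelian threefolds. Both are smooth over $\Z$ of relative dimension $6$. Let $\cA^\circ\subset\cA$ be the open locus of geometrically indecomposable threefolds; its complement has codimension $2$ in each fibre. The following form of Torelli's theorem holds in every characteristic.

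\begin{theorem}[Oort and Ueno \cite{OU}; Oort and Steenbrink \cite{OS}; Serre \cite{La01}]\label{torelli}
The Torelli morphism $\cM\to\cA^\circ$ is representable and finite of degree $2$. It is \'etale at the nonhyperelliptic curves, and its geometric fibre above a hyperelliptic Jacobian is a single point.
\end{theorem}

Let $\cU\subset\cA^\circ$ be the open nonhyperelliptic locus. For $A\in\cU(\F_q)$, set $\varepsilon(A)=1$ if $A$ is a Jacobian over $\F_q$, and $\varepsilon(A)=-1$ otherwise. Set $\varepsilon=0$ off $\cU$. This sign is known as Serre's obstruction. It is the reason why the theorem of Lauter and Serre \cite{La02} produces a genus $3$ curve with nearly the largest or nearly the smallest possible number of points, without saying which.

In odd characteristic, $\varepsilon(A)$ is the quadratic character of a value of the Siegel modular form $\chi_{18}$; see Lachaud, Ritzenthaler and Zykin \cite{LRZ}. This makes the sign computable for a given $A$, but it does not describe how the sign varies in an isogeny class. We shall use no formula for $\varepsilon$. We need only its branch locus, and the following theorem.

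\begin{theorem}[Chai \cite{Ch}]\label{chai}
Let $\ell\neq p$ be prime. The $\ell$-power Hecke orbit of an ordinary point is Zariski dense in $\cA\otimes\overline\F_p$.
\end{theorem}

\section{Proof of Theorem \ref{thm cur}}\label{proof cur}

The cubic $h_A$ is unchanged by isogenies, whereas we show that the signs of isogenous threefolds are uncorrelated. Averaging over isogenies of many prime degrees then separates the two. The averaging is analogous to K\'atai's use of the Tur\'an--Kubilius inequality \cite{Ka}.

For a stack $\mathcal Y$ of dimension $6$ over $\F_q$ and a function $F$ on the isomorphism classes in $\mathcal Y(\F_q)$, write
$$\int_{\mathcal Y}F=q^{-6}\sum_{x}\frac{F(x)}{\#\Aut x}.$$
For real functions on $\cA(\F_q)$, put $\langle F,F'\rangle=\int_\cA FF'$ and $\|F\|^2=\langle F,F\rangle$.

For the Deligne--Mumford stacks below, the weighted point count equals the point count of the coarse space. So Lang--Weil gives $\int_{\mathcal Y}1=e+O(q^{-1/2})$, where $e$ is the number of geometric components defined over $\F_q$. For a fixed level the implied constant is uniform in $p$, because each stack is a fibre of a stack of finite type over $\Z$. Similarly, the complement of $\cU$ has mass $O(q^{-1})$.

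Let $n$ be squarefree and prime to $p$. Let $\cA(n)$ classify pairs $(A,H)$, where $H\subset A[n]$ is maximal isotropic. The maps
$$s(A,H)=A,\qquad r(A,H)=A/H$$
are finite \'etale, and they are exchanged by $(A,H)\mapsto(A/H,A[n]/H)$. The geometric monodromy group of $A[n]$ is $\Sp_6(\Z/n)$ \cite{FC}, so $\cA(n)$ is geometrically irreducible. Define
$$(T_nF)(A)=\sum_HF(A/H),$$
where $H$ runs over the maximal isotropic subgroups of $A[n]$ defined over $\F_q$. Then $\langle F,T_nF'\rangle=\int_{\cA(n)}s^*F\cdot r^*F'$. Thus $T_n$ is self-adjoint. Also $T_\ell T_m=T_{\ell m}$ for distinct primes $\ell,m$.

\begin{lemma}\label{degrees}
Let $\ell$ and $m$ be distinct primes different from $p$, and put $d_\ell=T_\ell1$. As $q\to\infty$,
$$\int_\cA d_\ell\to1,\qquad\int_\cA d_\ell d_m\to1,\qquad\int_\cA d_\ell^2\to4.$$
\end{lemma}

\begin{proof}
These are the masses of $\cA(\ell)$, $\cA(\ell m)$ and $\cA(\ell)\times_\cA\cA(\ell)$. By Witt's theorem, the last stack has four geometric components, distinguished by the dimension of the intersection of the two subgroups. Each is defined over $\F_q$.
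\end{proof}

\begin{lemma}\label{uncorrelated}
For $\ell$ and $m$ as above, $\langle T_\ell\varepsilon,T_m\varepsilon\rangle\to0$ as $q\to\infty$.
\end{lemma}

\begin{proof}
Put $n=\ell m$ and $\mathcal V=s^{-1}\cU\cap r^{-1}\cU\subset\cA(n)$. Pulling back $\cM$ by $s$ and by $r$ gives two \'etale double covers of $\mathcal V$. Let $\widetilde{\mathcal V}$ be their product as $\Z/2$-torsors. Then
$$\langle T_\ell\varepsilon,T_m\varepsilon\rangle=\langle\varepsilon,T_n\varepsilon\rangle=\int_{\widetilde{\mathcal V}}1-\int_{\mathcal V}1.$$
It suffices to prove that $\widetilde{\mathcal V}$ is geometrically connected.

Suppose it is not, and work over $\overline\F_p$. The two double covers are then isomorphic, so they have the same branch divisor in $\cA(n)$. Let $\cH\subset\cA$ be the closure of the hyperelliptic locus, which is a divisor. By Theorem \ref{torelli}, and since $s$ and $r$ are \'etale, the two branch divisors are $s^{-1}\cH$ and $r^{-1}\cH$. Hence $A\in\cH$ implies $A/H\in\cH$ for every maximal isotropic $H\subset A[n]$.

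Apply this twice, choosing the $m$-part of the second isogeny to be dual to that of the first. We see that $\cH$ is stable under any two successive quotients by maximal isotropic subgroups of the $\ell$-torsion. So the divisor $\cH\cup T_\ell\cH$ is stable under the correspondence $T_\ell$. By the symplectic elementary divisor theorem, every isogeny which multiplies the principal polarization by a power of $\ell$ is a composite of such quotients. This divisor therefore contains the $\ell$-power Hecke orbit of each of its points.

Ordinary hyperelliptic curves of genus $3$ exist in every characteristic \cite{GP,PZ}. This contradicts Theorem \ref{chai}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm cur}]
The fibre of $\cM\to\cA$ above $A$ has $1+\varepsilon(A)$ rational points if $A\in\cU(\F_q)$, and at most one otherwise. Hence
\begin{equation}\label{reduction}
q^{-6}\sum_h|\Ncur(h)-\Nab(h)|=\langle\phi,\varepsilon\rangle+O(q^{-1}),
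\end{equation}
where $\phi(A)$ is the sign of $\sum_{h_{A'}=h_A}\varepsilon(A')/\#\Aut A'$. All we use about $\phi$ is that $|\phi|\leq1$ and that $\phi(A)$ depends only on $h_A$.

Fix $J\geq1$, and choose $J$ primes different from $p$ among the first $J+1$ primes. Let $T=\sum T_\ell$ and $D=\sum d_\ell$, summed over these primes. Lemma \ref{degrees} gives
$$\|D-J\|^2=4J+J(J-1)-2J^2+J^2+o(1)=3J+o(1).$$
Since $|T_\ell\varepsilon|\leq d_\ell$, Lemmas \ref{degrees} and \ref{uncorrelated} give
$$\|T\varepsilon\|^2\leq4J+o(1).$$

Isogenous threefolds have the same cubic, so $T\phi=D\phi$. As $T$ is self-adjoint,
$$J\langle\phi,\varepsilon\rangle=\langle\phi,T\varepsilon\rangle+\langle(J-D)\phi,\varepsilon\rangle.$$
By the Cauchy--Schwarz inequality, the right side is at most $(2+\sqrt3)\sqrt J+o(1)$ in absolute value. Thus the upper limit of \eqref{reduction} as $q\to\infty$ is at most $4/\sqrt J$. Since $J$ is arbitrary, the theorem follows.
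\end{proof}

\begin{remark}
The argument needs Jacobians to make up a positive proportion of the principally polarized abelian varieties. In genus $4$ the proportion has order $1/q$, and a bounded set of isogeny degrees no longer suffices.
\end{remark}

\section{Proof of Theorem \ref{thm trace}}\label{proof trace}

\begin{proof}
Let $\eta>0$. By Lemma \ref{fourier}, we can choose $M_0$ so that
$$\Bigl|\prod_\ell\tau_\ell(t)-\tau^{(M)}(t)\Bigr|<\eta$$
for every multiple $M$ of $M_0$ and all $q,t$. Take the multiple $M$ supplied by Theorem \ref{thm ab}. By Theorem \ref{thm cur}, the total mass of the curves is $(1+o(1))q^6$, and
$$\sum_t\Bigl|P_q(t)-\sum_{b_2,b_3}\nu_\infty(t,b_2,b_3)\nu^{(M)}(t,b_2,b_3)\Bigr|\leq\eta+o(1).$$

The mean of $\nu^{(M)}(t,b_2,b_3)$ over $b_2,b_3$ modulo $M$ is $\tau^{(M)}(t)$. The function $\sigma$ in \eqref{sigma} is uniformly continuous, and $\iint\sigma(x,x_2,x_3)\,dx_2\,dx_3=\ST(x)$. So Riemann sums give, uniformly in $t$,
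$$\sum_{b_2,b_3}\nu_\infty(t,b_2,b_3)\nu^{(M)}(t,b_2,b_3)=\frac{\ST(t/\sqrt q)\,\tau^{(M)}(t)+o(1)}{\sqrt q}.$$
Only the integers with $|t|\leq6\sqrt q$ contribute, and $\sum_tq^{-1/2}\ST(t/\sqrt q)\to1$. The sum in Theorem \ref{thm trace} is therefore at most $2\eta+o(1)$.
\end{proof}

\section{Corollaries}\label{cors}

The first corollary concerns the asymmetry studied in \cite{BHLR}.

\begin{corollary}
As $q\to\infty$, we have $\sum_t|P_q(t)-P_q(-t)|\to0$.
\end{corollary}

\begin{proof}
Multiplication by $-1$ preserves $\mathrm{USp}(6)$ and every $G_\ell$. So $\ST$ and the $\tau_\ell$ are even functions, and Theorem \ref{thm trace} applies.
\end{proof}

Convergence in total variation also lets us average bounded functions that are not determined by size and congruence conditions. Let $\lambda$ be the Liouville function, with $\lambda(0)=0$.

\begin{corollary}
For a random curve $C$ of genus $3$ over $\F_q$, the means of
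$$\lambda\bigl(|q+1-\#C(\F_q)|\bigr)\qquad\text{and}\qquad\lambda\bigl(\#\Jac C(\F_q)\bigr)$$
tend to $0$ as $q\to\infty$.
\end{corollary}

\begin{proof}
By Theorems \ref{thm ab} and \ref{thm cur} and the continuity of $\sigma$, it is enough to average over the following sets of $h$. Fix $M$ and $\eta>0$, and let each $b_i$ run through one class modulo $M$ in an interval of length $\eta q^{i/2}$, with $b_i=O(q^{i/2})$. The first assertion then follows from the prime number theorem for arithmetic progressions.

For the second, fix $b_1$ and put
$$n=h(q+1)=(q+1)^3-b_1(q+1)^2+b_2(q+1)-b_3.$$
As $b_2$ and $b_3$ vary, $n$ runs through one class modulo $M$ in an interval $I$ of length $(\eta+o(1))q^2$. Each such value is taken $(\eta/M+o(1))q^{1/2}$ times, apart from $O(q^{3/2})$ values near the ends of $I$, which are taken $O(q^{1/2})$ times. The elements of $I$ have size $x\sim q^3$, so the length of $I$ has order $x^{2/3}$. By Ramachandra's theorem \cite{Ra}, $\lambda$ has mean $o(1)$ in any fixed residue class on intervals $[x,x+x^\theta]$ with $\theta>7/12$. This completes the proof.
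\end{proof}

\end{document}
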